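\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{df}{Definition}[section]
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbf E}}
\def\P{{\mathbf P}}
\def\A{{\mathcal A}}
\def\eps{\varepsilon}
\let\phi=\varphi
\def\qed{\hfill $\square$}

\begin{document}

\title{The shape theorem for an infection in an interacting population}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a shape theorem for an infection carried by interacting particles
on $\Z^d$. The particles are in equilibrium and follow either a symmetric
zero-range process ($d\geq1$), or an exclusion process with finite-range,
uniformly positive rates, reversible for the Bernoulli measures ($d\geq2$).
The latter need not be attractive or of gradient type. At every density the
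infected region, divided by time, converges almost surely to a
deterministic convex body. In particular, the infection front on the
one-dimensional zero-range process has an asymptotic velocity.
\\[.3cm] {\bf Keywords:} spread of infection, shape theorem, zero-range
process, exclusion process, decoupling
\end{abstract}

\section{Introduction}

This paper is about the growth of an infection in a moving population whose
members interact. Particles jump on $\Z^d$ at rates that depend on the other
particles nearby. Initially the population is in equilibrium and only the
particles at the origin are infected. The infection passes on contact, is
never lost, and has no effect on the motion. One may equally think of a
rumour spreading through a crowd. The question is whether the infected
region has an asymptotic shape.

The first shape theorems for infections carried by random walks concern the
frog model, where healthy particles stand still. They are due to Alves,
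Machado, Popov~\cite{AMP} and Ram\'{\i}rez, Sidoravicius~\cite{RS}, and,
for a random initial configuration, to Alves, Machado, Popov,
Ravishankar~\cite{AMPR}. For a Poisson system of independent random walks,
Kesten and Sidoravicius proved linear growth~\cite{KS1} and then the shape
theorem~\cite{KS2}. B\'erard and Ram\'{\i}rez~\cite{BR} added a central
limit theorem on~$\Z$. Dauvergne and Sly~\cite{DS} obtained linear growth
when healthy and infected walks have different jump rates. All these proofs
rely on the independence of the walks.

For an interacting population the closest result is that of Baldasso and
Teixeira~\cite{BT}. They showed that on the one-dimensional zero-range
process the infection front stays between two lines of positive slope,
which leaves open whether it has a velocity. Epidemic phase transitions on
that process are studied in~\cite{BHO}. To our knowledge, no shape theorem
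has been proved for an infection on a zero-range process with nonlinear
rates, or for the exclusion dynamics below. Here we prove it for both.

One step of our proof has a parallel in~\cite{AMPR}. There, passage times from empty sites are
infinite, and subadditivity is rescued by restarting only from occupied
sites. The price is a detour, which is short with overwhelming probability.
We face a further obstacle: the restart happens at a random time, at which
the population is not in equilibrium. So we make the detour longer on
purpose. It is long enough to reach a region that is almost independent of
everything seen so far, and its cost is still sublinear.

Several tools are borrowed. Half-space passage times, the
Kesten--Hammersley second moment argument~\cite{H} and exposed points were
used in~\cite{KS2}. The renormalization of Step~4 is of the kind found
in~\cite{BT}, and decoupling of spatially separated regions was used
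in~\cite{ABHS} for random walks in dynamic environments. Growth by
isoperimetry, as in Step~3, appears in~\cite{BIN}. The entropy bound of
Step~2 is modelled on the $L^2$ cutoff estimate of~\cite{JLQY} and on the
entropy flow estimates of~\cite{F}.

We now define the two models. Let $\eta_t(x)$ be the number of particles at
$x$ at time~$t$, and fix $\Gamma\geq1$.

\smallskip\noindent
{\bf (ZR)} Let $d\geq1$, and let $g$ be nondecreasing, with $g(0)=0<g(1)$
and $g(k+1)-g(k)\leq\Gamma$. A site holding $k$ particles sends one of
them, chosen uniformly, to each neighbour at rate $g(k)$. Let $\nu$ be the
product measure with marginals proportional to $\rho^k/(g(1)\cdots g(k))$,
where $0<\rho<\sup g$. It is invariant (see~\cite{An}), and its marginals
have exponential tails. A particle becomes infected as soon as it shares a
site with an infected one.

\smallskip\noindent
{\bf (EX)} Let $d\geq2$, with at most one particle per site. If exactly one
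endpoint of an edge $b$ is occupied, the particle crosses $b$ at rate
$c_b(\eta)\in[\Gamma^{-1},\Gamma]$. The rates are translation covariant,
and $c_b$ depends on finitely many sites, none of them an endpoint of~$b$.
The Bernoulli measure $\nu$ of density $\rho\in(0,1)$ is then reversible.
Each edge carries an independent Poisson process of {\it marks\/} of rate
$\lambda>0$. At a mark, an infected particle at one endpoint infects the
particle at the other endpoint, if there is one.

\smallskip
In both cases $(\eta_t)_{t\in\R}$ is the stationary process with
marginal~$\nu$. An {\it infection path\/} is a right-continuous path
$\gamma$ with finitely many nearest-neighbour steps, such that
$\eta_t(\gamma(t))\geq1$ at all times, and each step either accompanies the
jump of a particle or, in (EX), crosses an edge at a mark. Write
$(x,s)\to(y,t)$ if an infection path leads from $x$ at time $s$ to $y$ at
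time $t\geq s$. This relation is transitive. It says that infecting the
particles at $(x,s)$ produces an infected particle at $(y,t)$. Let
\[
 \xi_t=\{y\in\Z^d:(0,0)\to(y,s)\mbox{ for some }s\leq t\}.
\]

Our main result is the following.
\begin{thm}
\label{main}
In each of the models {\rm (ZR)} and {\rm (EX)} there is a deterministic
compact convex set $\A\subset\R^d$, with the origin in its interior, such
that the following holds a.s.\ on $\{\eta_0(0)\geq1\}$. For every
$0<\eps<1$ and all large~$t$,
\[
 (1-\eps)t\A\cap\Z^d\subset\xi_t\subset(1+\eps)t\A,
\]
and every particle lying in $(1-\eps)t\A$ at time $t$ is infected.
\end{thm}

No restriction is placed on the density or on~$\lambda$. Linear $g$ gives
the independent walks of~\cite{KS2}, and constant $c_b$ gives the symmetric
simple exclusion process. For the initial condition of~\cite{BT} we obtain
the law of large numbers.

\begin{thm}
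\label{front}
Consider {\rm (ZR)} with $d=1$, and infect at time $0$ all particles in
$(-\infty,0]$. Let $r_t$ be the position of the rightmost infected particle
at time~$t$. Then $r_t/t$ converges a.s.\ to a constant $v\in(0,\infty)$.
\end{thm}

\section{Proofs}

\noindent
{\it Proof of Theorem~\ref{main}.}

\noindent
\underline{Step 1.} We start with local estimates. Let $|\cdot|$ be the
Euclidean norm and $B(r)=\{x\in\Z^d:|x|\leq r\}$. The letters $c,C$ denote
positive constants that may change from line to line. A quantity is
{\it negligible\/} if it is $O(n^{-K})$ for every~$K$ as the real parameter
$n$ grows. An event holds {\it with overwhelming probability\/} (w.o.p.) if
its complement has negligible probability. We shall freely translate such
events, intersect polynomially many of them, and replace $n$ by a multiple
or a power of~$n$.

\begin{lem}
\label{diff}
Let $\eps>0$. W.o.p., the trajectory $X$ of every particle that visits
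$B(n)$ during $[-n,n]$ satisfies
$|X(t)-X(s)|\leq n^\eps(1+|t-s|^{1/2})$ for all $s,t\in[-n,n]$.
\end{lem}

\noindent
{\it Proof.} A particle jumps at rate at most $2d\Gamma$. So w.o.p.\ all
the particles in question stay in $B(n^2)$ and make at most $n^{\eps/2}$
jumps per unit time. It is therefore enough to fix $t\geq1$ and to show
that a particle at the origin at time $0$ has
$|X(t)|>n^{\eps/2}(1+t^{1/2})$ with negligible probability, uniformly
in~$t$.

In (ZR), $X$ is a martingale. In (EX) we use the decomposition of Lyons and
Zheng~\cite{LZ}. Given $\eta_0(0)=1$, the configuration seen from the
particle is stationary, and its joint law with the increments of $X$ is
invariant under time reversal. Write $X(t)=M_t+I_t$, where $M$ is a
martingale and $I_t$ is the integral of the local drift. The same formula
for the process reversed on $[0,t]$ reads $-X(t)=\hat M_t+I_t$. Hence
$X(t)=(M_t-\hat M_t)/2$. All these martingales are compensated sums of unit
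jumps of bounded rate, so the exponential Chebyshev inequality gives the
bound $C\exp(-cn^{\eps/2})$. \qed

\begin{lem}
\label{local}
There are integers $\ell=n^{o(1)}$ and numbers $p=n^{-o(1)}$ such that, at
a given time, a given cube of side $\ell$ contains between $1$ and
$\ell^{d+1}$ particles w.o.p. Moreover, for any site $z$, conditionally on
the past up to time~$s$:
\begin{itemize}
\item[(i)] if an infected and a healthy particle are within distance
$3d\ell$ of~$z$, then with probability at least $p$ some healthy particle
becomes infected during $(s,s+\ell^3]$ within distance $\ell^3$ of~$z$;
\item[(ii)] if some particle is within distance $3d\ell$ of~$z$, then with
probability at least $p$ the site $z$ is occupied at some time in
$[s,s+\ell^3]$.
\end{itemize}
\end{lem}

\noindent
{\it Proof.} Take $\ell=\lceil(\log n)^2\rceil$ in (ZR) and
$\ell=\lceil(\log n)^{2/3}\rceil$ in (EX). The statement about cubes holds
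because $\nu$ is a product measure and, in (EX), $d\geq2$.

Construct (ZR) as follows. Each site $x$ has, for each neighbour $y$, a
unit Poisson process of points $(t,h)\in\R\times(0,\infty)$. Such a point
moves a particle from $x$ to $y$ at time $t$ if $h\leq g(\eta_{t-}(x))$. A
{\it track\/} starts at an occupied site and follows exactly the points
with $h\leq g(1)$. It is an infection path and a simple random walk, and
two tracks are independent until they meet. By the local limit theorem, the
tracks started from the two particles in (i) meet within time $\ell^2$,
without going farther than $\ell^3$ from~$z$, with probability at least
$c\ell^{-d}$. By then an infection has occurred on the track that was
healthy. Part (ii) follows in the same way with one track.

In (EX), a shortest lattice path between the two particles in (i) contains
a subpath, of length $r\leq C\ell$, that joins an infected particle to a
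healthy one through empty sites. Prescribe $r-1$ jumps of the infected
particle along it, followed by a mark on its last edge. Require these $r$
transitions to occur in consecutive time intervals of length $1/r$, while
nothing else happens on the edges meeting the subpath. This has probability
at least $(c/r)^r\geq n^{-o(1)}$. For (ii), move the nearest particle to
$z$ in the same way. \qed

\medskip
Applying (ii) on consecutive intervals of length $\ell^3$, we see that for
each $\eps>0$, w.o.p.,
\begin{equation}
\label{occ}
\begin{array}{l}
\mbox{every site of $B(n)$ is occupied at some time}\\
\mbox{in every subinterval of $[-n,n]$ of length $n^\eps$.}
\end{array}
\end{equation}

\medskip\noindent
\underline{Step 2.} Next we show that information travels diffusively. The
{\it environment\/} in a set $S$ consists of the trajectories
$t\mapsto\eta_t(x)$, $x\in S$, and, in (EX), of the marks on the edges
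inside~$S$. It determines the infection paths that stay in~$S$.

\begin{lem}
\label{dec}
Let $S_1,S_2\subset B(n)$ be at distance at least $n^{3/5}$. The joint law
of the environments in $S_1$ and $S_2$ during $[0,n]$ is within negligible
total variation distance of the product of its marginals, uniformly in
$S_1,S_2$.
\end{lem}

\noindent
{\it Proof.} It suffices to approximate the joint law by some product
measure.

\smallskip\noindent
{\bf 1.} The model (ZR). Let $U_i$ be the $n^{3/5}/3$-neighbourhood
of~$S_i$. Build $\eta^i$ from the initial values and Poisson points of
$\eta$ at the sites of $U_i$, and from a fresh independent copy elsewhere.
Then $\eta^1$ and $\eta^2$ are independent. Regard $\eta-\eta^i$ on $U_i$
as a collection of signed discrepancies. There are none at time~$0$. One
can be born only when a particle of either process jumps into $U_i$, and
the expected number of such jumps is at most~$n^C$. When a discrepancy
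leaves a site, choose uniformly which one moves. Since $g$ is nondecreasing
and Lipschitz, each discrepancy jumps to all neighbours at a common rate at
most~$\Gamma$, until it is cancelled or leaves~$U_i$. So it travels the
distance $n^{3/5}/4$ within time $n$ with negligible probability. Hence
w.o.p.\ $\eta=\eta^i$ on $S_i$ during $[0,n]$.

\smallskip\noindent
{\bf 2.} The model (EX). The marks are independent of $\eta$ and may be
ignored. Let $N(b)$ consist of $b$ and the sites on which $c_b$ depends,
and let the integer $r_0$ bound its diameter. We work in a large finite box
$V$, keeping only the edges with $N(b)\subset V$. We observe $\eta$ on
$S=S_1\cup S_2$ at finitely many times in $[0,n]$. Our bounds will not
depend on $V$ or on these times, so the lemma follows by refining the times
and letting $V\uparrow\Z^d$.

Let $\eta^b$ be $\eta$ with the values on $b$ exchanged, and put
\[
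 {\mathcal L}_bf(\eta)=c_b(\eta)(f(\eta^b)-f(\eta)),\qquad
 {\mathcal E}_b(f,h)=-\int h\,{\mathcal L}_bf\,d\nu .
\]
Let $f=f^{(s)}$ be the density with respect to $\nu$ of the law of $\eta_s$
given the observations up to time~$s$. Between observations,
$\partial_sf=\sum_b{\mathcal L}_bf$. For integers $r\geq0$ let
$\Lambda_r=\{x\in V:{\rm dist}(x,S)\leq r\}$, let $f_r$ be the
$\nu$-conditional expectation of $f$ given the configuration in
$\Lambda_r$, and set
\[
 H_r=\int f\log(f/f_r)\,d\nu,\qquad W=\sum_{r\geq0}e^{r/\tau}H_r,
 \qquad \tau=\sqrt n .
\]
The numbers $H_r$ are nonnegative and nonincreasing in~$r$. We claim that
\begin{equation}
\label{W}
 \E W\leq n^C\qquad\mbox{at all times }s\leq n.
\end{equation}
Initially $W=0$. An observation does not change the conditional law of
$\eta_s$ given its values in $\Lambda_r\supset S$, so it does not change
$\E H_r$. By Gronwall's lemma, it is enough to prove that between
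observations
\begin{equation}
\label{dW}
 \partial_sW\leq n^C+C\tau^{-2}W.
\end{equation}
Only the integrated form of (\ref{dW}) is needed. So we may assume $f>0$,
by mixing $f$ with the constant $1$ and passing to the limit.

\noindent
{\bf 2.1.} With $D_b={\mathcal E}_b(f,\log f)\geq0$, we have
\[
 \partial_sH_r=\sum_bJ_{b,r},\qquad
 J_{b,r}={\mathcal E}_b(f,\log f_r)-D_b.
\]
If $b\cap\Lambda_r=\emptyset$, then $J_{b,r}=-D_b$. If
$N(b)\subset\Lambda_r$, then $J_{b,r}\leq0$, because
$(x-y)\log(x/y)$ is jointly convex. Call the remaining edges
{\it $r$-near}.

For an $r$-near edge let $\bar f$ be the conditional expectation of $f$
given the configuration in $\Lambda_r\cup N(b)$. Then $\bar f\leq Cf_r$,
since $f_r$ is an average of $\bar f$ over boundedly many sites. Write
$\phi=\bar f(\eta^b)$, $\phi'=\bar f(\eta)$, $\psi=f_r(\eta^b)$,
$\psi'=f_r(\eta)$. By convexity again,
${\mathcal E}_b(\bar f,\log\bar f)\leq D_b$, whence
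\[
 J_{b,r}\leq\frac12\int c_b\,(\phi-\phi')
 \Big(\log\frac\psi\phi+\log\frac{\phi'}{\psi'}\Big)d\nu .
\]
By symmetry it suffices to bound the integrand where $\phi\geq\phi'$. There
it is at most $C(\psi+\phi)$, so
\begin{equation}
\label{J1}
 J_{b,r}\leq C.
\end{equation}
For a finer bound put $\Delta=\sqrt\phi-\sqrt{\phi'}$ and use
$\log x\leq2(\sqrt x-1)$. This gives
$(\phi-\phi')\log(\psi/\phi)\leq4\Delta|\sqrt\psi-\sqrt\phi|$. Recall that
$\phi'\leq C\psi'$. The term $(\phi-\phi')\log(\phi'/\psi')$ is therefore
at most $C\Delta|\sqrt{\phi'}-\sqrt{\psi'}|$ when $\phi\leq4\phi'$, and at
most $C\Delta^2$ otherwise. Now $\int c_b\Delta^2d\nu\leq CD_b$, and the
squared Hellinger distance is at most the relative entropy. By the
Cauchy--Schwarz inequality,
\begin{equation}
\label{J2}
 J_{b,r}\leq CD_b+C\sqrt{D_bI_{b,r}},\qquad
 I_{b,r}=\int\bar f\log(\bar f/f_r)\,d\nu .
\end{equation}
The sets $N(b)\setminus\Lambda_r$ lie in $\Lambda_{r+r_0}$ and can be
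divided into boundedly many families of disjoint sets. Relative entropy
with respect to a product measure is superadditive over disjoint sets.
Applying this conditionally on the configuration in $\Lambda_r$, we get
\begin{equation}
\label{I}
 \sum_{b\ r\mbox{\scriptsize-near}}I_{b,r}\leq C(H_r-H_{r+r_0}).
\end{equation}

\noindent
{\bf 2.2.} By (\ref{J1}), the $r$-near edges with $r\leq\tau$ contribute at
most $n^C$ to $\partial_sW$. For $r>\tau$ and small fixed $\kappa>0$,
(\ref{J2}) gives $J_{b,r}\leq\kappa\tau D_b+C_\kappa I_{b,r}/\tau$ when $n$
is large. An edge is $r$-near for at most $r_0$ values of~$r$. If it is
$r$-near, then it misses $\Lambda_{r'}$ for every $r'\leq r-r_0$. For
$r>\tau$ these indices $r'$ contribute at most $-c\tau e^{r/\tau}D_b$. So
for small $\kappa$ the total coefficient of each $D_b$ is nonpositive, and
(\ref{I}) yields
\[
 \partial_sW\leq n^C+\frac C\tau\sum_{r>\tau}e^{r/\tau}(H_r-H_{r+r_0}).
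\]
Summation by parts bounds the last sum by $CW/\tau$. For the first $r_0$
terms we use that $H_r\leq W/\tau$ when $r>\tau$, by monotonicity. This
proves (\ref{dW}) and~(\ref{W}).

\noindent
{\bf 2.3.} Let $U$ be the $n^{3/5}/2$-neighbourhood of $S_1$, and delete
the edges $b$ for which $N(b)$ meets both $U$ and $V\setminus U$. Under
this {\it cut\/} dynamics the observations in $S_1$ and $S_2$ are
independent. At most $n^C$ edges are deleted, and they all miss $\Lambda_r$
for $r=\lfloor n^{3/5}/4\rfloor$.

Fix an event determined by the observations. Let $P(s)$ be its probability
when the original dynamics is used before time $s$ and the cut dynamics
afterwards. Let $h^{(s)}\in[0,1]$ be its conditional probability in this
process, given the observations so far and~$\eta_s$. Then $P$ is
continuous, and between observations
\[
 P'(s)=\sum_{b\ {\rm deleted}}\E\int h^{(s)}{\mathcal L}_bf^{(s)}d\nu .
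\]
For deleted edges ${\mathcal L}_bf_r=0$. By Pinsker's inequality each
integral is at most $2\Gamma\|f-f_r\|_1\leq2\Gamma\sqrt{2H_r}$ in absolute
value. By (\ref{W}), $\E H_r\leq n^Ce^{-r/\sqrt n}$, so $|P(n)-P(0)|$ is
negligible. \qed

\medskip\noindent
\underline{Step 3.} We now bound the cost of a detour, uniformly in its
starting point and starting time.

\begin{lem}
\label{detour}
Let $\eps>0$. W.o.p., for all $x,y\in B(n)$ and $-n\leq s\leq t\leq n$ with
$\eta_s(x)\geq1$ and $t-s\geq n^\eps(|x-y|+1)$, the site $y$ is reached
from $(x,s)$ by time~$t$, and $(x,s)\to(y,t)$ if $\eta_t(y)\geq1$.
\end{lem}

\noindent
{\it Proof.} We may assume $\eps<1$. Put $\delta=\eps/20$ and fix an
integer $R\in[n^{4\delta},n^2]$. We claim that w.o.p., if the origin is
occupied and infected at time $0$, then all particles lying in $B(R)$ at
time $0$ are infected by time $n^\delta R$.

Give a particle that is at $x$ at time $0$ the permanent weight
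$\exp(-\|x\|_1/R)$. Let $\Phi$ and $\Psi$ be the current total weights of
the infected and of the healthy particles. Their sum is constant and $\Phi$
is nondecreasing. Consider the {\it cells\/}
$\ell k+\{0,\ldots,\ell-1\}^d$, $\|k\|_\infty\leq nR$, with weights
$\pi(k)=\exp(-\ell\|k\|_1/R)$. Divide $[0,n^\delta R]$ into {\it rounds\/}
of length~$\ell^3$. By Lemmas~\ref{diff} and~\ref{local} and Markov's
inequality, w.o.p.\ all of the following hold:
\begin{itemize}
\item no particle that visits the cells moves farther than $R$ during
$[0,n^\delta R]$;
\item at the start of each round, each cell contains between $1$ and
$\ell^{d+1}$ particles;
\item the particles outside the cells always have total weight at most
$e^{-n/4}$.
\end{itemize}
In particular $\Phi+\Psi\leq n^C$, and the weight of a particle in cell $k$
is within a constant factor of $\pi(k)$. Suppose that the claim fails. Then
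$\Phi\geq1$ and $\Psi\geq c$ throughout, so that
\begin{equation}
\label{ratio}
 |\log(\Phi/\Psi)|\leq C\log n .
\end{equation}

For a set $U$ of cells, let $\partial U$ consist of the cells of $U$
adjacent to a cell of its complement $U^c$. Then
\begin{equation}
\label{cheeger}
 \pi(\partial U)\geq cR^{-1}\min\{\pi(U),\pi(U^c)\}.
\end{equation}
Indeed, in dimension one, one of $U,U^c$ misses~$0$. Its weight on each
side of $0$ is at most $CR$ times the weight of its innermost point there,
and that point or its inner neighbour lies in $\partial U$. In higher
dimension $\pi$ is a product. Take two independent samples from the
normalized $\pi$, turn the first into the second one coordinate at a time,
and apply the one-dimensional bound to each change.

At the start of a round, let $\mathcal I$ and $\mathcal H$ be the sets of
cells that contain an infected and a healthy particle, respectively. They
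cover all cells, $\pi({\mathcal I})\geq n^{-o(1)}\Phi$, and
$\pi({\mathcal H})\geq n^{-o(1)}\Psi$. Let $\mathcal M$ be the set of cells
of $\mathcal I$ that belong or are adjacent to~$\mathcal H$. It contains
${\mathcal I}\cap{\mathcal H}$ and
$\partial({\mathcal I}\setminus{\mathcal H})$, so (\ref{cheeger}) gives
\[
 \pi({\mathcal M})\geq n^{-o(1)}R^{-1}\min\{\Phi,\Psi\}.
\]
Let $G$ be the total weight of those $k\in{\mathcal M}$ for which the event
in Lemma~\ref{local}(i), with $z=\ell k$, occurs during the round. Call the
round {\it successful\/} if $G\geq p\,\pi({\mathcal M})/2$. Whatever the
past, $G\leq\pi({\mathcal M})$ and the conditional mean of $G$ is at least
$p\,\pi({\mathcal M})$. So each round is successful with conditional
probability at least $p/2$, and w.o.p.\ there are at least
$n^{\delta-o(1)}R$ successful rounds.

A newly infected particle is credited to at most $n^{o(1)}$ cells, whose
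weights are comparable to its own. Hence a successful round raises $\Phi$
by at least $n^{-o(1)}R^{-1}\min\{\Phi,\Psi\}$, and raises
$\log(\Phi/\Psi)$ by at least $n^{-o(1)}R^{-1}$. The total increase is at
least $n^{\delta-o(1)}$, which contradicts (\ref{ratio}). The claim is
proved.

Now let $\eta_t(y)\geq1$. Follow a particle from $(x,s)$ until time
$\lceil s\rceil$. By Lemma~\ref{diff}, a particle found at $(y,t)$ is at
that time within distance $|x-y|+Cn^\delta(1+\sqrt{t-s})$ of it. Let $R$ be
the least integer exceeding both this distance and $n^{4\delta}$. Then
$1+n^\delta R\leq t-s$, and the translates of the claim give
$(x,s)\to(y,t)$. The other assertion follows from this one and (\ref{occ}),
both applied with $\eps/2$. \qed

\medskip\noindent
\underline{Step 4.} Here we remove the factor $n^\eps$, and also bound the
speed from above.

\begin{lem}
\label{linear}
There is $C_0\geq1$ such that w.o.p., for all $x,y\in B(n)$ and
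$-n\leq s\leq t\leq n$:
\begin{itemize}
\item[(a)] every infection path with $\gamma(s)=x$ has
$|\gamma(t)-x|\leq C_0(t-s)+n^{1/2}$;
\item[(b)] if $\eta_s(x)\geq1$ and $t-s\geq C_0|x-y|+n^{2/3}$, then $y$ is
reached from $(x,s)$ by time~$t$, and $(x,s)\to(y,t)$ if $\eta_t(y)\geq1$.
The paths can be chosen within distance $n^{2/3}$ of the segment $[x,y]$.
\end{itemize}
\end{lem}

\noindent
{\it Proof.} Let $L_{k+1}=L_k^{3/2}$ and $a_{k+1}=a_k(1+L_k^{-1/4})$, with
$a_0\geq1$ and $L_0$ so large that $a_k\leq2a_0$ for all~$k$. Abbreviate
$L=L_k$ and $L'=L_{k+1}$.

\smallskip\noindent
{\bf 1.} The recursion. Let $F_k$ be events determined by the environment
in $B(L_k^{1.1})$ during $[0,L_k^{1.1}]$. Call a point
$(z,j)\in B(2L')\times\{0,\ldots,\lfloor(L')^{1.1}\rfloor\}$ {\it bad\/} if
the translate of $F_k$ by $(z,j)$ occurs. Suppose that, outside an event of
negligible probability in~$L'$,
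\begin{equation}
\label{two}
 F_{k+1}\mbox{ forces two bad points whose sites are at distance}
 \geq3L^{1.1}.
\end{equation}
Lemma~\ref{dec} with $n=3(L')^{1.1}$ applies to the two translates, and
gives
\[
 \P[F_{k+1}]\leq(L')^{2d+3}\,\P[F_k]^2+\theta(L')
\]
with $\theta$ negligible. In both applications below, $\theta$ does not
depend on $L_0$ or~$a_0$. Writing $\P[F_k]=L_k^{-q_k}$, we obtain
\[
 q_{k+1}\geq\min\Big\{\frac43q_k-(2d+3),\,
 -\frac{\log\theta(L')}{\log L'}\Big\}-1 .
\]
If $L_0$ is large and $q_0\geq12(d+2)$, this implies first that
$q_k\geq12(d+2)$ for all~$k$, and then that $q_k\to\infty$. Thus $\P[F_k]$
is negligible in~$L_k$.

\smallskip\noindent
{\bf 2.} Proof of (a). Let $F_k$ be the event that some infection path
starts from the origin at a time $s\in[0,1)$ and gets to distance at least
$L_k$ by time $s+L_k/a_k$. For fixed $L_0$, $\P[F_0]\to0$ as
$a_0\to\infty$, because the transitions in a bounded space-time region are
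finite in number and occur at distinct times. So we can make $q_0$ as large
as required.

Take a path realizing $F_{k+1}$, and cut it when its distance from the
origin first reaches $j(L+1)$, $j=1,2,\ldots$ This gives
$\lfloor L'/(L+1)\rfloor$ pieces, each with displacement at least~$L$. A
piece starting at $(z,s)$ lasts more than $L/a_k$ unless
$(z,\lfloor s\rfloor)$ is bad. If the bad sites are pairwise closer than
$3L^{1.1}$, at most $4L^{0.1}$ pieces start at them. The path then lasts at
least $(L'-5L^{1.1})/a_k>L'/a_{k+1}$, a contradiction. So (\ref{two})
holds.

Given $n$, choose $k$ with $n^{1/4}\leq L_k\leq n^{3/8}$. W.o.p.\ no
translate of $F_k$ by an integer point of $B(n^2)\times[-n-1,n]$ occurs.
Then a path moves less than $L_k$ in any time interval of length
$L_k/(2a_0)$, and (a) follows.

\smallskip\noindent
{\bf 3.} Proof of (b). Choose $L_0$ anew and put $a_0=L_0^{1/20}$. Let
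$F_k$ now be the event that there are $s\in[0,1)$ with $\eta_s(0)\geq1$,
and $y\in B(L_k)$, such that no infection path from $(0,s)$ inside
$B(L_k^{1.1})$ reaches $y$ by time $s+a_kL_k$. By Lemma~\ref{detour} and
(a), $\P[F_0]$ is negligible in $L_0$, so $q_0$ is large when $L_0$ is.

To check (\ref{two}), suppose that the bad sites are pairwise closer than
$3L^{1.1}$. Given $y\in B(L')$, choose sites $0=x_0,\ldots,x_J=y$ within
distance $\sqrt d$ of the segment $[0,y]$, with $|x_{j+1}-x_j|\leq L$ and
$J\leq L'/(L-2\sqrt d)+1$. From a site $x_j$ that is not bad at any time,
the infection reaches $x_{j+1}$ within time $a_kL$, whenever it arrives.
Let $j_1$ and $j_2$ be the first and last of the other indices below~$J$,
if there are any. Then $|x_{j_1}-x_{j_2+1}|\leq4L^{1.1}$, and by
Lemma~\ref{detour} w.o.p.\ this gap is crossed within time $L^{1.15}$. The
total time is at most $Ja_kL+L^{1.15}\leq a_{k+1}L'\leq2(L')^{1.05}$. By
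(a), w.o.p.\ the resulting path stays in $B((L')^{1.1})$. This
proves~(\ref{two}).

Given $n$, choose $k$ as before. W.o.p.\ none of the relevant translates of
$F_k$ occurs. Moving along $[x,y]$ in steps of length at most $L_k$, we
reach $y$ by time $s+4a_0|x-y|+2a_0L_k$, staying within distance
$2L_k^{1.1}$ of the segment. Enlarge $C_0$ so that $C_0\geq4a_0$. The
arrival time is then at most $t-n^{0.6}$. If $\eta_t(y)\geq1$, follow one
particle until time $t-n^{0.6}$. By Lemma~\ref{diff} it stays within
distance $n^{0.55}$ of~$y$. Lemma~\ref{detour} joins it to $(y,t)$, and by
(a) this last piece stays within distance $Cn^{0.6}$ of~$y$. \qed

\medskip\noindent
\underline{Step 5.} We turn to subadditivity. Fix a unit vector
$u\in\R^d$, and call $x\cdot u$ the {\it height\/} of~$x$. For real
$n\geq1$ put
\[
 \Pi_n=\{x\in B(n^{1.1}):x\cdot u\geq-n^{0.8}\}.
\]
Consider the first time at which an infection path that starts in
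$B(\sqrt n)$ at time $0$, and stays in $\Pi_n$, reaches height at
least~$n$. Let $Z_n$ be the minimum of this time and $2C_0n$. W.o.p.\
$B(\sqrt n)$ is not empty at time~$0$, so by Lemma~\ref{linear}, w.o.p.,
\begin{equation}
\label{Zbounds}
 n/C_0-Cn^{1/2}\leq Z_n<2C_0n .
\end{equation}

\begin{df}
A family of events $(E_t)$, indexed by large real~$t$, is {\it typical\/}
if $\sum_k\P[E^c_{\theta2^k}]<\infty$ for every $\theta>0$.
\end{df}
Events that hold w.o.p.\ are typical. Typicality is preserved by finite
intersections, by deterministic translations depending on~$t$, and by
multiplying $t$ by a constant.

\begin{lem}
\label{sub}
There is $\mu(u)\in[1/C_0,2C_0]$ such that, for every $\delta>0$, typically
$|Z_n-\mu(u)n|\leq\delta n$.
\end{lem}

\noindent
{\it Proof.} Let $n/2\leq m\leq2n$ be large and $N=n+m$. Let $y$ be the
endpoint of a path realizing $Z_n$, chosen by a fixed rule. If
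$Z_n=2C_0n$, let $y$ be a site nearest to $(n+d)u$. The pair $(y,Z_n)$ is
determined by the environment in $S_1=\Pi_n\cap\{x\cdot u\leq n+1\}$.

Now we make the detour. Let $y'$ be a site nearest to $y+2N^{0.8}u$, let
$t'=\lceil Z_n+N^{0.85}\rceil$, and let $Z'$ be the translate of $Z_m$ by
$(y',t')$. Since $N^{1.1}-n^{1.1}-m^{1.1}\geq cN^{1.1}$,
\[
 y'+\Pi_m\subset S_2:=\Pi_N\cap\{x\cdot u\geq n+N^{0.8}/2\}.
\]
Apply Lemma~\ref{linear}(b) with $N^{1.1}$ in place of~$n$. W.o.p.\ it
joins $(y,Z_n)$, inside $\Pi_N$, to every site of $y'+B(\sqrt m)$ that is
occupied at time~$t'$. By (\ref{Zbounds}) and a union bound over $(y',t')$,
w.o.p.\ neither $Z_n$ nor $Z'$ is truncated. Concatenating the three paths,
we get w.o.p.
\begin{equation}
\label{concat}
 Z_N\leq Z_n+Z'+2N^{0.85}.
\end{equation}
If the environments in $S_1$ and $S_2$ were independent, then by
stationarity $Z'$ would be independent of $Z_n$ and distributed as $Z_m$.
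By Lemma~\ref{dec}, again with $N^{1.1}$ in place of~$n$, this is true up
to a negligible error in total variation. All the variables lie in
$[0,2C_0N]$, so (\ref{concat}) gives
\begin{eqnarray}
 \E Z_N&\leq&\E Z_n+\E Z_m+CN^{0.85},\label{first}\\
 \E Z_{2n}^2&\leq&4\E Z_n^2-2\,{\rm Var}\,Z_n+Cn^{1.85}.\label{second}
\end{eqnarray}

By (\ref{first}), for a large constant $C'$ the function
$\zeta(n)=\E Z_n+C'n^{0.85}$ satisfies $\zeta(n+m)\leq\zeta(n)+\zeta(m)$
for large $n/2\leq m\leq2n$. We use the argument of de Bruijn and
Erd\H os~\cite{dBE}. Fix a large $L$ and write $N=qL+r$, with $q\geq2$ an
integer and $0\leq r<L$. The parts $\lceil q/2\rceil L$ and
$\lfloor q/2\rfloor L+r$ have ratio in $[1/2,2]$. Splitting repeatedly, we
get $\zeta(N)\leq(q-1)\zeta(L)+\zeta(L+r)$, and so
$\limsup\zeta(N)/N\leq\zeta(L)/L$. Hence $\E Z_n/n$ has a limit $\mu(u)$,
which lies in $[1/C_0,2C_0]$ by~(\ref{Zbounds}).

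With $w_n=\E Z_n^2/n^2$, inequality (\ref{second}) becomes
\[
 {\rm Var}(Z_n/n)\leq2(w_n-w_{2n})+Cn^{-0.15}.
\]
The right side is summable along $n=\theta2^k$, and Chebyshev's inequality
finishes the proof. \qed

\medskip\noindent
\underline{Step 6.} It remains to identify the shape. Put $h(u)=1/\mu(u)$
and
\[
 \A=\{x\in\R^d:x\cdot u\leq h(u)\mbox{ for all unit vectors }u\}.
\]
This set is compact and convex, and contains the ball of radius
$1/(2C_0)$. Below, Lemma~\ref{linear} is applied with a large multiple of
$t$ in place of~$n$.

\begin{lem}
\label{outer}
Let $\eps>0$. Typically, every infection path that starts in $B(t^{2/3})$
at a time in $[0,t]$ stays in $(1+\eps)t\A$ up to time~$t$.
\end{lem}

\noindent
{\it Proof.} By Lemma~\ref{linear}(a) these paths stay in $B(2C_0t)$. By
compactness, it is enough to fix $u$ and $\delta>0$ and to show that
typically none of them reaches height $n=(h(u)+\delta)t$.

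Suppose that $\gamma$ does, and stop it at that moment. Let $(z,s)$ be a
lowest point of~$\gamma$, so that $z\cdot u\leq t^{2/3}$. Fix a small
$\kappa>0$ and put $M=3dC_0$. Let $z'$ be a point of
$\lceil\kappa t\rceil\Z^d$ nearest to $z-d\kappa tu$, and choose
$s'\in\kappa t\Z$ with $M\kappa t\leq s-s'\leq(M+1)\kappa t$. Then
$z'\cdot u\leq z\cdot u-\kappa t/3$ and $|z-z'|\leq2d\kappa t$. The number
of possible pairs $(z',s')$ is bounded independently of~$t$.

W.o.p., for each such pair $z'+B(\sqrt n)$ contains a particle at time
$s'$. Lemma~\ref{linear}(b) joins this particle to $(z,s)$ inside
$z'+\Pi_n$. Continuing along $\gamma$, we remain in $z'+\Pi_n$ and reach
height $z'\cdot u+n$. So the translate of $Z_n$ by $(z',s')$ is at most
$(1+(M+1)\kappa)t$. But by Lemma~\ref{sub}, typically all these translates
are at least
\[
 (\mu(u)-\kappa)n=\big(1+\delta\mu(u)-\kappa(h(u)+\delta)\big)t .
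\]
For small $\kappa$ this is a contradiction. \qed

\medskip
Call $v\in\R^d$ {\it attainable\/} if, for every $\delta>0$, typically some
infection path starts in $B(\delta t)$ at time $0$ and comes within
distance $\delta t$ of $tv$ by time $(1+\delta)t$.

\begin{lem}
\label{inner}
Every point of $\A$ is attainable.
\end{lem}

\noindent
{\it Proof.} The set of attainable points is closed by definition. To see
that it is convex, let $v,w$ be attainable and $0<\alpha<1$. Take a path
for $v$ with parameter $\alpha t$. Take a path for $w$ with parameter
$(1-\alpha)t$, translated in space by a site nearest to $\alpha tv$ and in
time by $\alpha t+(2C_0+2)\delta t$. The end of the first path is within
distance $2\delta t$ of the start of the second, and precedes it by at
least $(2C_0+1)\delta t$. So Lemma~\ref{linear}(b) joins them. The
resulting path comes within distance $2\delta t$ of
$t(\alpha v+(1-\alpha)w)$ by time $t+(2C_0+3)\delta t$. As $\delta$ is
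arbitrary, convexity follows.

A compact convex set is the closed convex hull of its exposed points
\cite[Theorem~18.7]{Ro}. So let $v$ be the unique maximizer of $x\cdot u$
on $\A$, for some unit vector~$u$. By Lemma~\ref{sub} and (\ref{Zbounds}),
with $n=h(u)t$, typically a path from $B(\sqrt n)$ at time $0$ reaches a
site $y$ with $y\cdot u\geq h(u)t$ by time $(1+\delta)t$. By
Lemma~\ref{outer}, typically $y/t$ belongs to
\[
 K_\delta=\{x\in(1+\delta)^2\A:x\cdot u\geq h(u)\}.
\]
These compact sets are therefore nonempty. As $\delta\downarrow0$ they
decrease to the nonempty set $\{x\in\A:x\cdot u\geq h(u)\}$. Since
$x\cdot u\leq h(u)$ on $\A$, that set is $\{v\}$. Thus $K_\delta$ shrinks
to $\{v\}$, and $v$ is attainable. \qed

\medskip
We can now conclude. Fix a small $\delta>0$, and cover $\A$ by finitely
many balls of radius $\delta$ centred at points $v_i\in\A$. Typically the
paths of Lemma~\ref{inner} for all the $v_i$, translated in time by
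$2C_0\delta t$, exist. If $\eta_0(0)\geq1$, Lemma~\ref{linear}(b) joins
$(0,0)$ to their starting points. Each site of $t\A$ is within distance
$2\delta t$ of one of their endpoints. Applying Lemma~\ref{linear}(b) once
more, we find that typically, if $\eta_0(0)\geq1$, then for all
$t'\in[(1+6C_0\delta)t,3t]$ we have $t\A\cap\Z^d\subset\xi_{t'}$, and every
particle in $t\A$ at time $t'$ is infected.

For each integer $m\geq1$, the Borel--Cantelli lemma shows that a.s.\ this
statement and that of Lemma~\ref{outer} hold for $t=2^{j/m}$ and all
large~$j$. Take $\delta$ small and $m$ large, and recall that $\xi_t$
increases with~$t$. Theorem~\ref{main} follows. \qed

\medskip\noindent
{\it Proof of Theorem~\ref{front}.} By reflection symmetry $\A=[-v,v]$ for
some $v\in(0,\infty)$. An infection path from $(-\infty,0]$ to a positive
site visits the origin on the way. So Lemma~\ref{outer}, applied along
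$t=2^{j/m}$, gives $\limsup r_t/t\leq v$ a.s. On the other hand, some site
of $(-\infty,0]$ is occupied at time~$0$. By Theorem~\ref{main} applied to
that site, for each small $\eps>0$ and all large $t$, every particle in
$[(1-2\eps)vt,(1-\eps)vt]$ at time $t$ is infected. By Lemmas~\ref{diff}
and~\ref{local}, this interval contains a particle for all large~$t$. Hence
$\liminf r_t/t\geq v$ a.s. \qed

\section{Remarks about other populations}

The specific form of the dynamics was used only to prove
Lemmas~\ref{diff}--\ref{dec}. In particular, we never needed the population
to forget its past at a fixed location, and we never compared different
densities. The assumption $d\geq2$ in (EX) enters only through
Lemma~\ref{local}.

Two natural extensions are not covered. If the particles have a drift,
then Lemma~\ref{diff} fails, and information may travel at a positive speed
different from that of the particles. If the infection changes the jump
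rates, as in~\cite{DS}, then it is no longer described by paths in a fixed
environment, and the concatenation~(\ref{concat}) is not available.

\begin{thebibliography}{99}

\bibitem{AMP} O.S.M.~Alves, F.P.~Machado, S.Yu.~Popov.
The shape theorem for the frog model.
{\it Ann.\ Appl.\ Probab.} {\bf 12} (2002), 533--546.

\bibitem{AMPR} O.S.M.~Alves, F.P.~Machado, S.Yu.~Popov, K.~Ravishankar.
The shape theorem for the frog model with random initial configuration.
{\it Markov Process.\ Related Fields} {\bf 7} (2001), 525--539.

\bibitem{An} E.D.~Andjel. Invariant measures for the zero range process.
{\it Ann.\ Probab.} {\bf 10} (1982), 525--547.

\bibitem{ABHS} W.S.~Arcanjo, R.~Baldasso, M.R.~Hil\'ario, R.S.~dos Santos.
Law of large numbers for ballistic random walks in dynamic random
environments under lateral decoupling.
{\it Ann.\ Inst.\ H.~Poincar\'e Probab.\ Statist.} (2025).

\bibitem{BHO} R.~Baldasso, M.R.~Hil\'ario, I.~Ornelas.
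Epidemic phase transitions in the zero-range process. arXiv:2607.22908.

\bibitem{BT} R.~Baldasso, A.~Teixeira.
Spread of an infection on the zero range process.
{\it Ann.\ Inst.\ H.~Poincar\'e Probab.\ Statist.} {\bf 56} (2020),
1898--1928.

\bibitem{BR} J.~B\'erard, A.~Ram\'{\i}rez.
Fluctuations of the front in a one-dimensional model for the spread of an
infection. {\it Ann.\ Probab.} {\bf 44} (2016), 2770--2816.

\bibitem{dBE} N.G.~de Bruijn, P.~Erd\H os.
Some linear and some quadratic recursion formulas II.
{\it Indag.\ Math.} {\bf 14} (1952), 152--163.

\bibitem{BIN} D.~Burago, S.~Ivanov, A.~Novikov.
A survival guide for feeble fish.
{\it St.~Petersburg Math.~J.} {\bf 29} (2018).

\bibitem{DS} D.~Dauvergne, A.~Sly.
Spread of infections in a heterogeneous moving population.
arXiv:2105.11947.

\bibitem{F} J.~Fritz. On the diffusive nature of entropy flow in infinite
systems: remarks to a paper by Guo--Papanicolau--Varadhan.
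{\it Comm.\ Math.\ Phys.} {\bf 133} (1990), 331--352.

\bibitem{H} J.M.~Hammersley. Postulates for subadditive processes.
{\it Ann.\ Probab.} {\bf 2} (1974), 652--680.

\bibitem{JLQY} E.~Janvresse, C.~Landim, J.~Quastel, H.-T.~Yau.
Relaxation to equilibrium of conservative dynamics I: zero-range processes.
{\it Ann.\ Probab.} {\bf 27} (1999), 325--360.

\bibitem{KS1} H.~Kesten, V.~Sidoravicius.
The spread of a rumor or infection in a moving population.
{\it Ann.\ Probab.} {\bf 33} (2005), 2402--2462.

\bibitem{KS2} H.~Kesten, V.~Sidoravicius.
A shape theorem for the spread of an infection.
{\it Ann.\ of Math.} {\bf 167} (2008), 701--766.

\bibitem{LZ} T.J.~Lyons, W.A.~Zheng. A crossing estimate for the canonical
process on a Dirichlet space and a tightness result.
{\it Ast\'erisque} {\bf 157--158} (1988), 249--271.

\bibitem{RS} A.F.~Ram\'{\i}rez, V.~Sidoravicius.
Asymptotic behavior of a stochastic combustion growth process.
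{\it J.~Eur.\ Math.\ Soc.} {\bf 6} (2004), 293--334.

\bibitem{Ro} R.T.~Rockafellar. {\it Convex Analysis.}
Princeton University Press, 1970.

\end{thebibliography}

\end{document}
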